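# Strongly connected percolation on critical Boltzmann planar maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We orient each edge of a critical Boltzmann planar map by a fair coin and study the strongly connected component of its boundary. For a boundary of length $\ell$, we prove that the expected number of vertices in this component is asymptotic to $C\ell^\theta$, with
$$\theta=\frac52-\frac3\pi\arccos\frac y2=1.5837\ldots,\qquad y^3+2y^2-y-3=0 .$$
The exponent is transcendental. The proof rewrites strong components as a perimeter cascade with signed weights, and computes its transform by a cycle lemma for walks. Through the KPZ relation, the result predicts the dimension $1.8035\ldots$ for strongly connected clusters of the randomly oriented square lattice.

## 1. Introduction

Our starting point is the work of Chen, Curien and Maillard [CCM] on loop-decorated quadrangulations. They organize the perimeters of nested gaskets into a multiplicative cascade and compute its Biggins transform from the cyclic symmetry of a random walk. The volume exponent is a point where this transform equals one. We apply this idea to a question about directed graphs.

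Orient every edge of a graph by a fair coin. The set of vertices reachable from a given vertex is distributed as a cluster of bond percolation with parameter $1/2$ [McD]. The *strong component* of the vertex consists of those vertices which it can reach and which can also reach it. Simulations in [dN+] indicate that in two dimensions strong components have critical exponents of their own, with a fractal dimension close to $1.80$. To our knowledge, no exact value has been derived for any planar model. We obtain it for random planar maps.

**Definition of the model.** A *disk* of perimeter $\ell\ge1$ is a rooted planar map whose root face is bounded by a simple cycle of length $\ell$. Loops and multiple edges are allowed. We orient the boundary as a directed cycle, and each inner edge in either direction. An oriented disk with $m$ inner edges has weight $24^{-m}$. The total weight $Z_\ell$ is finite, and we normalize it to a probability. The underlying map is then a critical Boltzmann map, with on average of order $\ell^2$ vertices, and its inner edges are oriented independently.

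Let $S_\ell$ be the number of inner vertices in the strong component of the boundary. Let $y=1.14789\ldots$ be the real root of $y^3+2y^2-y-3$, and put
$$\omega=\frac2\pi\arccos\frac y2=0.6108\ldots,\qquad \theta=\frac{5-3\omega}2 .$$

**Theorem 1 (Size of the strong component).** *There is a constant $C\in(0,\infty)$ such that*
$$\mathbb E[S_\ell]\sim C\,\ell^{\theta}\qquad\text{as }\ell\to\infty .$$
*Moreover, $(\ell^{-\theta}S_\ell)_{\ell\geq 1}$ is bounded in $L^q$ for $q=5/(2\theta)>1$. The number $\theta$ is transcendental.*

**Remark.** The moment bound shows that $\ell^{-\theta}S_\ell$ is tight and that $\liminf\mathbb P(S_\ell\ge c\ell^\theta)>0$ for some $c>0$. So the mean is not carried by rare events. For comparison, the set reachable from the boundary has exponent $7/4$. We do not prove the corresponding statement on the square lattice; Appendix A states it as a conjecture.

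The proof has three parts.

**A cascade with signed weights.** Strong components are distributed as the monochromatic components obtained by colouring percolation clusters with "$-1$ colours" (Lemma 2). This lets us use the gasket decomposition of percolation, in which primal and dual gaskets alternate. The weights are signed, but the two generating functions that we follow still have nonnegative coefficients.

**A formula for walks.** The universal formula for maps with two marked faces takes us across a primal gasket. To cross a dual gasket we must follow chains of faces of one colour. We handle these chains by expressing a partition function through walks that stay negative, and applying the cycle lemma (Lemma 4).

**From the transform to the exponent.** The two crossings act on powers $x^\lambda$ through the multipliers
$$\frac1{2\cos\pi\lambda}\qquad\text{and}\qquad\frac{\sin(\pi\lambda/4)}{\sin(5\pi\lambda/4)} .$$
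The first is the Biggins transform of [CCM] at $n=1$, up to a change of variable. Because of the signs, their product must equal $-1$, which gives
$$D(\lambda):=\sin\frac{9\pi\lambda}4+2\sin\frac{\pi\lambda}4=0 .$$
The smallest positive root is $\omega$. Section 4 proves that this root governs the asymptotics.

**Related works.** The gasket decomposition is due to Borot, Bouttier and Guitter [BBG1, BBG3]. It was applied to percolation on triangulations in [BCM]. The closest earlier result is that of Liu, Sun, Yu and Zhuang [LSYZ], who compute the one-arm exponent when clusters are coloured red with a probability $r\in(0,1)$. Their equation, continued formally to $r=-1$, leads to $D(\lambda)=0$. Their proof does not cover this value, and we do not use it.

Lemma 2 is a refinement of the convolution formula for the Tutte polynomial [KRS]. The function $Y$ of Section 3 is modelled on the spectral curve of the two-matrix model [Eyn]. Section 4 is an elementary instance of Kondrat'ev's analysis at a corner [Kon]. Other percolation exponents given by non-classical equations are the backbone exponent [NQSZ] and the monochromatic three-arm exponent [Cai].

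## 2. The gasket decomposition

### 2.1 Counting disks

Let $v$ be the origin of the root edge of a disk, and let $e$ be the next edge around $v$ on the inner side. One of three things happens.

1. The edge $e$ is on the boundary. Then $v$ has degree two, and erasing it leaves a disk of perimeter $\ell-1$ (nothing if $\ell=1$).
2. The edge $e$ leads to an inner vertex. We slit the disk along $e$ and erase the copy of $v$ of degree two. This leaves a disk of perimeter $\ell+1$.
3. The edge $e$ is a chord. We cut along it and erase the copy of $v$ of degree two. This leaves disks of perimeters $i$ and $\ell+1-i$, with $1\le i\le\ell$.

With $Z_0=1$, this gives
$$Z_\ell=Z_{\ell-1}+\frac1{12}Z_{\ell+1}+\frac1{12}\sum_{i=1}^{\ell}Z_iZ_{\ell+1-i}.\tag{1}$$
Tutte's enumeration [Tut] gives $Z_1=4/3$. Thus $\mathcal Z(z)=\sum_{\ell\ge1}Z_\ell z^{\ell-1}$ solves a quadratic equation, whose solution is parametrized by
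$$z=\frac{(1-\epsilon)(1+2\epsilon)}{6(1+\epsilon)},\qquad \mathcal Z=\frac{2(1+3\epsilon)}{(1+\epsilon)(1+2\epsilon)} .\tag{2}$$
Here $z=0$ corresponds to $\epsilon=1$. The singularity at $\epsilon=0$ gives
$$\mathcal Z(1/6)=2,\qquad Z_\ell\sim c\,6^\ell\ell^{-5/2}.\tag{3}$$

### 2.2 Strong components and $-1$ colours

Consider bond percolation with parameter $1/2$ on a finite connected graph with a root vertex $o$. Colour the cluster of $o$ red. Colour every other cluster red with weight $r$ and blue with weight $1-r$. The *red component* is the connected component of $o$ in the subgraph induced by the red vertices; it may use closed edges. Its law is polynomial in $r$, so it makes sense as a signed measure for every real $r$.

**Lemma 2.** *At $r=-1$, the red component has the law of the strong component of $o$ in a uniform orientation.*

*Proof.* Let the graph be $\mathsf G$, with $m$ edges. Give each cluster a uniform colour among $N$ colours, and let $\Pi$ be the partition into monochromatic connected components. The block of $o$ is distributed as the red component with $r=1/N$. For a partition $\Pi$ into connected sets,
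$$\mathbb P(\Pi)=2^{-m}\,\chi_{\mathsf G/\Pi}(N)\prod_{B\in\Pi}\ \sum_{A\subset E(B)}N^{-k(B,A)} .$$
Here $\chi_{\mathsf G/\Pi}$ is the chromatic polynomial of the quotient graph without its loops, and $k(B,A)$ is the number of components of $(B,A)$. The resulting identity between Laurent polynomials may be evaluated at $N=-1$.

By Stanley's theorem [Sta], $\chi_{\mathsf G/\Pi}(-1)$ is $(-1)^{|\Pi|}$ times the number of acyclic orientations of the quotient. The sum attached to $B$ becomes $-T_B(0,2)$, where $T_B$ is the Tutte polynomial. By Las Vergnas' theorem [LV], $T_B(0,2)$ counts the strongly connected orientations of $B$. The signs cancel, and the product counts the orientations whose strong components are the blocks of $\Pi$. ∎

From now on $r=-1$.

### 2.3 Wired and free maps

Put $\tau=24^{-1/2}$ and $\gamma=1/(2\tau)=\sqrt6$. We write generating series in a variable $X$, and regard them as functions of
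$$x=X-\gamma .$$

A *wired map* of perimeter $p$ is a percolated rooted map whose root face has degree $p$ and is bordered by open edges only. Its boundary need not be simple. It has a weight $\tau$ for each side of an edge that is not on the root face. Let $W_p$ be the total weight, with $W_0=1$, and let $W(x)=\sum_pW_pX^{-p-1}$.

A *free map* is the dual of a wired map, with open and closed edges exchanged. It has a root vertex of degree $p$, all of whose edges are closed.

The root edge of a wired map is either a bridge or lies on a disk. Hence $X=1/W+W+\tau\mathcal Z(\tau W)$. Substituting (2), with $\eta=1/\epsilon$, gives
$$W=\frac\gamma3+x(1-\eta)=\frac\gamma3\Big(1-\frac2{\eta^2+\eta}\Big),\qquad \eta^3-\eta=\frac{2\gamma}{3x}.\tag{4}$$
The map $x\mapsto\eta$ is a conformal bijection from the complement of $I=[-3\sqrt2,0]$ in the sphere onto
$$\mathcal H=\{a+ib:\ a>0,\ 3a^2-b^2>1\}.$$

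We record three consequences of (4).

- We have $W_p\gamma^{-p}=O(p^{-5/3})$.
- We have $W'<0$ on $\mathbb R\setminus I$, and $\Im W<0$ in the upper half-plane.
- For $x\in I$, the three roots of the cubic are $\eta(x\pm i0)$ and $-\eta(-x)$. They sum to zero, so
$$W(x+i0)+W(x-i0)+W(-x)=X .\tag{5}$$

The *gasket* of a wired map is the open cluster of its boundary. An inner face of degree $j$ of the gasket has some number $p\geq 0$ of closed half-edges attached to its corners, which can be placed in $\binom{j+p-1}p$ ways. Contracting the contour of the face turns its content into a free map of degree $p$.

For a series $a(x)=\sum_p a_pX^{-p-1}$, we therefore put
$$\tilde a_j=\sum_{p\ge0}\binom{j+p-1}p\tau^{j+p}a_p,\qquad\text{so that}\qquad\sum_{j\ge1}\tilde a_jX^{j-1}=a(-x).$$
The gasket is a Boltzmann map with face weights $\tilde W_j$.

By duality, the same holds for the *dual gasket* of a free map. Its root face corresponds to the root vertex. Each of its inner faces contains a wired map, whose gasket is an outermost open cluster. Two faces share an edge exactly when the corresponding clusters are joined by a closed edge.

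We use the following classical formulas for Boltzmann maps with nonnegative face weights and finite pointed partition functions; see [BG1, BG2, Eyn] and the one-cut lemma in [BBG2]. Write the cut of $W$, in the variable $X$, as $[\mathsf a-2\mathsf b,\mathsf a+2\mathsf b]$. In our case $\mathsf a>0$ and $\mathsf a+2\mathsf b=\gamma$. Put
$$P_{p,h}=[\zeta^h]\big(\mathsf a+\mathsf b(\zeta+\zeta^{-1})\big)^p\ \ge 0 .$$
Gaskets of perimeter $p$ with a marked vertex have total weight $P_{p,0}$. Those with a second rooted face of degree $j$, itself unweighted, have total weight
$$W_{p,j}=\sum_{h\ge1}hP_{p,h}P_{j,h}.$$
If $X=\mathsf a+\mathsf b(\zeta+\zeta^{-1})$ with $|\zeta|\le1$, then
$$\sum_{p\ge1}P_{p,0}\frac{X^{-p}}p=\log\frac{X\zeta}{\mathsf b},\qquad\sum_{p\ge1}P_{p,h}\frac{X^{-p}}p=\frac{\zeta^h}h\quad(h\ge1).\tag{6}$$

### 2.4 Crossing a primal gasket

A *mark of type $0$* is a vertex. A *mark of type $k\ge1$* is a rooted inner face of degree $k$ bordered by open edges, whose sides have weight $1/\gamma$ in place of $\tau$. Marks of positive type are needed only in Section 4.3.

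Fix a type. Let $f_p$ be the total weight of coloured wired maps with a mark in the red component of the boundary. Let $-g_p$ be the total weight of coloured free maps with a mark in the red component of the root vertex; the root vertex itself cannot be marked.

As series in $\tau$, both $f_p$ and $g_p$ have nonnegative coefficients. To see this, contract the edges that are forced to be open and apply Lemma 2.

- The series $f_p$ counts oriented maps whose mark is strongly connected to the boundary.
- In a free map, delete the root vertex. The cluster of the mark must be red, which gives the factor $r=-1$. Its red component must contain a neighbour of the deleted vertex. So $g_p$ counts oriented maps in which the strong component of the mark contains such a neighbour.

Note that $g_0=0$, and that $f_0$ equals $1$ for type $0$ and $0$ otherwise. Let $f$ and $g$ be the generating series of these numbers, with primitives
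$$F(x)=-f_0\log X+\sum_{p\ge1}f_p\frac{X^{-p}}p,\qquad G(x)=\sum_{p\ge1}g_p\frac{X^{-p}}p .$$
Put $J=0$ for type $0$, and $J(x)=(1+x/\gamma)^k$ for type $k\geq 1$.

**Proposition 3.** *The series $F$ and $G$ converge absolutely for $|X|\ge\gamma$. The function $F+f_0\log X$ extends analytically off $I$, and continuously up to both sides of $I$. For some constant $\kappa$ and all $x\in I$ near $0$,*
$$F(x+i0)+F(x-i0)+G(-x)=J(x)+\kappa .\tag{7}$$
*For types $k\ge1$, the function $F$ off $I$ and the function $G$ on $|X|\ge\gamma$ are bounded uniformly in $k$.*

*Proof.* The mark lies either in the gasket or inside one of its faces. Hence
$$f_p+\sum_{j\ge1}\frac{W_{p,j}}j\,\tilde g_j=s_p,\tag{8}$$
where $s_p=P_{p,0}$ for type $0$ and $s_p=\gamma^{-k}W_{p,k}$ for type $k$. All terms are nonnegative. Summing against $X^{-p}/p$ and using (6), we get
$$F=F^{\rm src}-\sum_{h\ge1}c_h\zeta^h,\qquad c_h=\sum_jP_{j,h}\frac{\tilde g_j}j\ge0 .$$
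Here $F^{\rm src}=\log(\zeta/\mathsf b)$ for type $0$, and $F^{\rm src}=\sum_{h\ge1}\gamma^{-k}P_{k,h}\zeta^h$ for type $k$.

At $X=\gamma$ we have $\zeta=1$. So (8) bounds $\sum_p f_p\gamma^{-p}/p+\sum_hc_h$ by a finite constant, which can be taken to be $1/2$ for all $k\ge1$.

On the cut, $|\zeta|=1$ and $X^j=P_{j,0}+\sum_{h\ge1}P_{j,h}(\zeta^h+\zeta^{-h})$. Also $\sum_j\tilde g_jX^j/j=G(-x)-G(\gamma)$. With $\nu$ the arcsine law on $I$, it follows term by term that
$$\sum_hc_h=\frac12\sum_p\frac{g_p}p\Big(\gamma^{-p}-\int(\gamma-x)^{-p}\,\nu(dx)\Big)\ \ge\ c\sum_p\frac{g_p}p\gamma^{-p}$$
for an absolute constant $c>0$. This proves the convergence and the bounds. The same expansion of $X^j$ on the cut gives (7). ∎

## 3. A formula for walks

We now cross a dual gasket. The main step is an identity valid for any face weights.

Colour the inner faces of a rooted map red or blue. Call a red face *active* if it is joined to the root face by a chain of red faces, consecutive ones sharing an edge. A face of degree $j$ has weight $a_j$ if it is active. Inactive red faces and blue faces have two other sequences of weights, which we keep fixed. Let $B_0$ be the generating series of these maps by perimeter, in powers $X^{-p-1}$, and put
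$$\mathcal Y=X-\sum_{j\ge1}a_jX^{j-1}-B_0 .$$

**Lemma 4.** *For every $m\ge0$, the coefficient $[X^{-1}]\,\mathcal Y^{m+1}$ does not depend on $(a_j)$, as a formal series in the face weights.*

*Proof.* Consider maps whose root face has $m$ consecutive *closed* sides followed by $p$ *open* sides. We require that each closed side has a blue inner face across it. Only open sides make red faces active. Let $B_{m,p}$ be their total weight, and $B_m=\sum_{p\ge0}B_{m,p}X^{-p-1}$.

For $p\ge1$, look across the first open side. We find an active face, or a blue face, or another open side of the root face. In the second case the side may be declared closed. Thus
$$B_{m,p}=\sum_ja_jB_{m,p+j-2}+B_{m+1,p-1}+\sum_{i=0}^{p-2}B_{0,i}B_{m,p-2-i}.$$
Writing $[\,\cdot\,]_{<0}$ for the part with negative powers of $X$, we obtain
$$B_{m+1}=[\mathcal YB_m]_{<0},\qquad B_0=-[\mathcal Y]_{<0}.$$

Regard the coefficients of $\mathcal Y$ as the step weights of a walk on $\mathbb Z$. Then $-B_{m,0}$ is the weight of the walks from $0$ to $-1$ in $m+1$ steps that are negative at all positive times. A sequence of integers with sum $-1$ has exactly one cyclic shift whose partial sums are all negative. Hence
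$$B_{m,0}=-\frac1{m+1}[X^{-1}]\,\mathcal Y^{m+1}.$$
A map counted by $B_{m,0}$ has no open side, and so no active face. ∎

Define
$$Y(x)=X+W(-x)-W(x).$$

**Proposition 5.** *The function $Y$ maps the circle $|X|=\gamma$ onto a rectifiable Jordan curve. There is a function $H$, analytic inside this curve and continuous up to it, such that $G$ extends analytically off $I$ and*
$$G(x)-F(-x)=H(Y(x))\qquad\text{for }|X|\le\gamma,\ x\notin I .\tag{9}$$
*For types $k\ge1$, both $G$ and $H$ are bounded uniformly in $k$.*

*Proof.* We first show that $Y$ is injective off $I\cup(-I)$. On $I$, equation (5) gives $\Re Y=\frac12X+\frac32W(-x)$, whose derivative is at least $\frac12$. Since $Y-\gamma$ is odd, the same bound holds on $-I$. Elsewhere on the real line, $Y'\ge1$.

Now $Y'\to1$ at infinity, and its three singularities on the real line have order at most $1/2$. The minimum principle gives $\Re Y'\ge\frac12$ in the upper half-plane. So $Y$ is injective on the closed upper half-plane. It also satisfies $\Im Y\ge\Im x$ there, and injectivity follows by reflection. In particular the image of the circle is a rectifiable Jordan curve, and the slit disk is mapped inside it.

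Next apply Lemma 4 to the dual gasket of a coloured free map. Each face takes the colour of the cluster it contains, and this cluster belongs to the red component exactly when the face is active. Give a weight $\varepsilon$ to a mark in the red component, and work modulo $\varepsilon^2$. Blue faces have weight $2\tilde W_j$ and inactive red faces have weight $-\tilde W_j$. Active faces have weight $-(\tilde W_j+\varepsilon\tilde f_j)$, and $B_0=W-\varepsilon g$. Thus
$$\mathcal Y=Y+\varepsilon\big(g(x)+f(-x)\big),$$
and the lemma gives
$$[X^{-1}]\ Y^m\,\big(g(x)+f(-x)\big)=0\qquad(m\ge0).$$

This is an identity of formal series in $\tau$. It converges absolutely at our value of $\tau$. Indeed, the Laurent coefficients of the majorant $(X+W(-x)+W(x))^m$ on $|X|=\gamma$ are $O(|n|^{-5/3})$, and Proposition 3 applies.

The function $U(x)=G(x)-F(-x)$ is continuous on the circle and has formal derivative $-(g(x)+f(-x))$. Integration by parts gives $\oint U\,Y^{m-1}dY=0$ for all $m\ge1$. A continuous function on a rectifiable Jordan curve with vanishing moments extends analytically to the interior. This defines $H$, with $|H|\le\max|U|$.

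Finally, $H(Y(x))+F(-x)$ is analytic in the slit disk and equals $G$ on the circle. By Morera's theorem it continues $G$. ∎

## 4. The singular exponent

The goal of this section is the following statement.

**Proposition 6.** *For marks of type $0$ there is $c>0$ such that, as $x\to0$ with $|\arg x|<\pi$,*
$$F(x)=F(0)-c\,x^{\omega}+O(|x|^{0.65}).$$

### 4.1 A difference equation

Let $T$ be the shift by $i\pi/2$, and let
$$\mathcal D\Phi(u)=\Phi(u+\tfrac{9\pi i}4)+2\Phi(u+\tfrac{\pi i}4)-2\Phi(u-\tfrac{\pi i}4)-\Phi(u-\tfrac{9\pi i}4).$$
Then $\mathcal De^{\lambda u}=2iD(\lambda)e^{\lambda u}$. Also $\mathcal D=T^{-9/2}P(T)$, where, with $s=t+1/t$,
$$P(t)=t^9+2t^5-2t^4-1=t^4(t-1)(s-1)(s^3+2s^2-s-3).$$
The cubic is irreducible and has discriminant $-31$. Its two non-real roots have negative real part. So $P$ has nine simple roots $t=e^{i\pi\lambda/2}$. Modulo $4$, the corresponding $\lambda$ are $0$, $\pm\omega$, $\pm\frac23$, and four values with real part in $(1,3)$.

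Write $\Sigma_b=\{u:\Re u<0,\ |\Im u|<b\}$.

**Lemma 7.** *Let $\delta>0$ and $\sigma\in\{1/3,\,0.65\}$. Suppose that $\Phi$ is analytic and bounded by $K$ in $\Sigma_{9\pi/4+2\delta}$, and that $|\mathcal D\Phi(u)|\le Ke^{\sigma\Re u}$ in $\Sigma_{2\delta}$. Then, for $u\in\Sigma_{9\pi/4+\delta}$ with $\Re u<-2$,*
$$\Phi(u)=c_0+c_1e^{\omega u}+O(Ke^{\sigma\Re u}),\qquad c_0,c_1=O(K).$$
*The implied constants depend only on $\delta$.*

We prove the lemma in Section 4.4.

### 4.2 Expansion at the corner

Fix a type $k$, and put $\bar k=\max(k,1)$. We view $F$ and $G$ as functions of $u=\log x$.

By (4), $Y=\gamma+x(\eta(x)+\eta(-x)-1)$. For $\pm\Im x>0$ this gives
$$\gamma-Y=a\,e^{\mp5\pi i/6}\,x^{2/3}\big(1+O(x^{1/3})\big),$$
where $a>0$ and the correction is a convergent series in $x^{1/3}$. We view $H$ as a function of $\frac32\log\big((\gamma-Y)/a\big)$. The curve of Proposition 5 has a vertical tangent at $\gamma$. So $H$ is analytic when this variable has a sufficiently negative real part and an imaginary part in a neighbourhood of $[-\pi/2,\pi/2]$.

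Equations (7) and (9) become
$$F(u+i\pi)+F(u-i\pi)+G(u)=J(-e^u)+\kappa,\tag{10}$$
$$G(u\pm i\pi)-F(u)=H\big(u\mp\tfrac{i\pi}4+\rho_\pm(u)\big),\tag{11}$$
where $\rho_\pm$ is analytic, independent of $k$, and $O(e^{\Re u/3})$.

These equations continue our functions across the cut. First, (10) continues $F$ to $|\Im u|\le2\pi$. Then (11) continues $G$ to $|\Im u|\le3\pi/2$. Finally, (10) continues $F$ to $|\Im u|\le5\pi/2$.

Set $v=u+\log\bar k+A$, with $A$ a large absolute constant. For $\Re v<0$, all these continuations are bounded uniformly in $k$. Moreover $J(-e^u)-J(0)=O(e^{\Re v})$, also uniformly.

Evaluate the two equations (11) at $u\pm i\pi/4$ respectively, and subtract them. Eliminating $G$ with (10), we obtain, on a half-strip around the real axis,
$$\mathcal DF(u)=O(e^{\Re v})+O(e^{\Re v/3})\cdot\sup|H'| ,\tag{12}$$
where the supremum is over a small fixed neighbourhood of $u$.

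Since $H$ is bounded, Lemma 7 with $\sigma=1/3$ gives $F=\text{const}+O(e^{\Re v/3})$. By (10) and (11), the same holds for $H$ near the real axis. Cauchy's estimate gives $H'=O(e^{\Re v/3})$, so the right side of (12) is $O(e^{2\Re v/3})$. A second application of Lemma 7, with $\sigma=0.65$, gives
$$F(x)=F(0)+C_k\,x^\omega+O\big((\bar k|x|)^{0.65}\big)\tag{13}$$
for small $\bar k|x|$. This holds uniformly in $k$, on a sector slightly wider than $|\arg x|\le9\pi/4$.

### 4.3 The leading coefficient does not vanish

We write $f_p^{(k)}$ and $F_k$ to indicate the type. Suppose that $C_0=0$.

**Step 1: all the $C_k$ vanish.** Take an oriented wired map with a mark of type $k$ that is strongly connected to the boundary. Put a new vertex in the marked face, and join it to each of the $k$ corners by two edges with opposite orientations. Give fixed orientations to the edges of the marked face that are not on the root face.

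The new vertex is strongly connected to the boundary. The construction is at most $k$-to-one, and changes weights by a factor bounded in terms of $k$. Thus $f_p^{(k)}\le K_kf_p^{(0)}$ for all $p$. For real $x>0$ it follows that
$$0\le F_k(0)-F_k(x)\le K_k\big(F_0(0)-F_0(x)\big)=O(x^{0.65}).$$
Hence $C_k=0$ for every $k$.

**Step 2: passing to the limit.** Shift the arguments of $F$, $G$ and $H$ by $-\log k$, and let $k\to\infty$. By Propositions 3 and 5, the shifted functions are uniformly bounded on the closed strips of half-widths $\pi$, $\pi$ and $\pi/4$ respectively. By (10) and (11), they are locally bounded on wider strips. Along a subsequence they converge to bounded analytic functions on the full strips.

The limits satisfy (10) and (11) with $\rho_\pm=0$ and $J(x)=e^{x/\gamma}$. By (13) and Step 1, each limit is a constant plus $O(e^{0.65\Re u})$ as $\Re u\to-\infty$.

Subtract these constants, and take the transforms $\hat F(\lambda)=\int_{\mathbb R}F(u)e^{-\lambda u}du$, and likewise $\hat G$ and $\hat H$. They are finite for $0<\lambda<0.65$. Shifting contours in (10) and (11) gives
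$$2\cos(\pi\lambda)\hat F+\hat G=\gamma^{-\lambda}\Gamma(-\lambda),\qquad e^{\pm i\pi\lambda}\hat G-\hat F=e^{\mp i\pi\lambda/4}\hat H .$$
Eliminating $\hat H$ yields $\sin(5\pi\lambda/4)\hat G=\sin(\pi\lambda/4)\hat F$. Therefore
$$D(\lambda)\,\hat F(\lambda)=\sin(5\pi\lambda/4)\,\gamma^{-\lambda}\,\Gamma(-\lambda).$$
At $\lambda=\omega$ the left side vanishes and the right side does not. This contradiction shows that $C_0\ne0$. Since $F_0$ decreases on $(0,\infty)$, we have $C_0<0$. Proposition 6 follows from (13). ∎

### 4.4 Proof of Lemma 7

Write the roots of $P$ as $t_j=e^{i\pi\lambda_j/2}$, with $\sigma-4<\Re\lambda_j<\sigma$. Let $L_j$ be their Lagrange interpolation polynomials, and put $\Phi_j(u)=(L_j(T)\Phi)(u-2\pi i)$. These functions are analytic and $O(K)$ in $\Sigma_{\pi/4+2\delta}$. They satisfy
$$\Phi\big(u+(m-4)\tfrac{i\pi}2\big)=\sum_jt_j^m\,\Phi_j(u)\quad(0\le m\le8),$$
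$$\Phi_j(u+\tfrac{i\pi}4)-t_j\Phi_j(u-\tfrac{i\pi}4)=\frac{\mathcal D\Phi(u)}{P'(t_j)} .$$

Fix $j$, and put $\psi=e^{-\lambda_ju}\Phi_j$ and $\mu=\sigma-\Re\lambda_j\in(0,4)$. Then
$$E(u):=\psi(u+\tfrac{i\pi}4)-\psi(u-\tfrac{i\pi}4)=O(Ke^{\mu\Re u}).$$
Consider the Cauchy integral
$$\psi_1(u)=\frac2{\pi i}\int_{-\infty}^{-1}\frac{E(w)\,dw}{1+e^{4(w-u)}} .$$
For $\Re u<-3/2$, moving the path of integration continues $\psi_1$ to $|\Im u|<\pi/4+\delta$. There it is $O(Ke^{\mu\Re u})$. By the residue theorem it has the same difference $E$ as $\psi$.

So $\psi-\psi_1$ has period $i\pi/2$, and is a Laurent series in $e^{4u}$. Its growth excludes negative powers. Hence
$$\Phi_j=d_je^{\lambda_ju}+O(Ke^{\sigma\Re u}),\qquad d_j=O(K).$$
Since $\Phi_j$ is bounded, $d_j=0$ when $\Re\lambda_j<0$. The only exponents that can remain are $0$ and $\omega$. Summing over $j$ proves the lemma. ∎

## 5. Proof of the main theorem

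### 5.1 The first moment

Consider marks of type $0$. Cut a wired map at the separating vertices of its boundary.

If the marked vertex is on the boundary, we see a cycle of irreducible pieces around it. These maps contribute $\log(XW)$ to $\sum_{p\ge1}f_pX^{-p}/p$. Otherwise the marked vertex is an inner vertex of a disk, with a wired map attached at each boundary vertex of this disk. Therefore
$$\sum_{\ell\ge1}\frac{Z_\ell\,\mathbb E[S_\ell]}\ell\,z^\ell=F(x)-\log W(x),\qquad z=\tau W(x).\tag{14}$$

By (4), $6z=1-2/(\eta^2+\eta)$, which is injective on $\mathcal H$. On $\partial\mathcal H$, writing $\eta=a+ib$, we have $a\ge1/\sqrt3$ and
$$\Re(\eta^2+\eta)=1+a-2a^2<1 .$$
So $|z|>1/6$ on $\partial\mathcal H$. As $\eta\to\infty$ in $\mathcal H$, the variable $1-6z$ covers every sector of half-angle less than $2\pi/3$ near $0$, and $x\sim c(1-6z)^{3/2}$.

The right side of (14) is thus analytic in a $\Delta$-domain of radius $1/6$. By Proposition 6 it equals
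$$c'-c''(1-6z)^{3\omega/2}+O\big(|1-6z|^{0.975}\big),\qquad c''>0 .$$
Since $0<3\omega/2<0.975$, the transfer theorem [FS, Chapter VI] gives $Z_\ell\,\mathbb E[S_\ell]\sim c'''\,6^\ell\ell^{-3\omega/2}$ with $c'''>0$. Dividing by (3), we get $\mathbb E[S_\ell]\sim C\ell^\theta$.

### 5.2 The moment bound

Perform the step of Section 2.1. Given its outcome, the new disks are independent Boltzmann disks. Turning their boundaries into directed cycles can only enlarge strong components. So, in the three cases, $S_\ell$ is at most
$$S_{\ell-1},\qquad 1+S_{\ell+1},\qquad S_i+S'_{\ell+1-i}$$
respectively.

For a function $h$, let $\mathcal Lh(\ell)$ be the expected sum of $h$ over the perimeters of the new disks. Take $h(\ell)=6^\ell/Z_\ell$, which is of order $\ell^{5/2}$. By (1) and (3),
$$\mathcal Lh(\ell)\le h(\ell)\Big(\frac16+\frac12+\frac16\sum_{j\le\ell}6^{1-j}Z_j\Big)=h(\ell)\Big(1-\frac16\sum_{j>\ell}6^{1-j}Z_j\Big)\le h(\ell)-c\,\ell .\tag{15}$$

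Let $q=5/(2\theta)\in(1,2)$. Define the size of a disk as its perimeter plus twice its number of inner edges. Each step produces disks of strictly smaller size. Put
$$m_n(\ell)=\mathbb E\big[S_\ell^q;\ \text{size}\le n\big].$$

We use the inequality $(a+b)^q\le a^q+b^q+q\,a^{q-1}b$, with $a$ attached to the disk of larger perimeter. A split whose smaller perimeter is $i$ has probability $O(i^{-5/2})$. Independence, Jensen's inequality and Section 5.1 give
$$m_{n+1}(\ell)\le\mathcal Lm_n(\ell)+C\ell^{\theta(q-1)}\Big(1+\sum_{i\le\ell}i^{\theta-5/2}\Big)\le\mathcal Lm_n(\ell)+C'\ell .$$
The last inequality uses $\theta>3/2$ and $\theta q=5/2$. By (15) and induction, $m_n\le(C'/c)\,h$ for all $n$. Letting $n\to\infty$ gives $\mathbb E[S_\ell^q]=O(\ell^{\theta q})$.

### 5.3 Transcendence

If $\omega$ were rational, all algebraic conjugates of $y=2\cos(\pi\omega/2)$ would be real. This is false, since its minimal polynomial has discriminant $-31$. If $\omega$ were an irrational algebraic number, the Gelfond–Schneider theorem would make $e^{i\pi\omega/2}$ transcendental. This is also false, since it is a root of $P$. So $\omega$ and $\theta$ are transcendental, and Theorem 1 is proved. ∎

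## Appendix A. Relation with the square lattice

This appendix is heuristic and is not used above.

Theorem 1 gives the quantum exponent $\Delta=1-\theta/2$. For uniform planar maps, the KPZ relation [DS] converts it into the Euclidean one-arm exponent
$$\frac23\Delta(1+2\Delta)=\frac{9\omega^2-1}{12}.$$
For the reachable set, $\omega$ is replaced by $1/2$, and this formula returns the percolation exponent $5/48$.

**Conjecture.** *In the randomly oriented square lattice, the strong component of the origin reaches distance $R$ with probability $R^{-\alpha+o(1)}$, where*
$$\alpha=\frac3{\pi^2}\arccos^2\frac y2-\frac1{12}=0.19649\ldots$$

The corresponding dimension is $2-\alpha=1.8035\ldots$, which is consistent with the simulations of [dN+]. The value of $\alpha$ is slightly below $2\times5/48$, which is what independent incoming and outgoing arms would give. A proof would seem to require conformal invariance of the incoming and outgoing clusters jointly. We do not know how to deduce this from the conformal invariance of each one.
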